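\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\pP{{\mathbb P}}
\def\fF{{\mathbb F}}
\def\QED{\hspace{\fill}\mbox{\rule[0pt]{1.5ex}{1.5ex}}}

\begin{document}

\title{File Synchronization at the Information-Theoretic Limit in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An encoder must describe an $n$-bit file, in one message, to a decoder holding an edited version that the encoder has not seen. Random binning gives the shortest message but takes exponential time to decode, while the known polynomial-time schemes are optimal only in order. We show that the limit itself can be reached in polynomial time. A single encoder, which knows neither the side-information nor the edit model, sends $(1+o(1))k+\tilde O(\sqrt n)$ bits. From these the decoder recovers any file to which its finite-state model gives probability at least $2^{-k}$. This attains the minimum rate of Ma, Ramchandran and Tse for bursty deletions, the minimum rate of every other finite-state edit process, and the optimal rate for a constant fraction of worst-case edits. With shared randomness, a refinement handles any number $t=o(n)$ of worst-case edits using the optimal $(1+o(1))t\log(n/t)$ bits. For decoders that use their model as a black box, we prove that the $\sqrt n$ term is unavoidable.
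\end{abstract}

\section{Introduction}

A server holds the current version $x$ of a file, and a client holds an old version $y$. If the server knew $y$, it could send a list of the edits. By the Slepian--Wolf principle \cite{SW}, a random hash of $x$ of about the same length is enough even when the server does not know $y$. The client, however, must then search through exponentially many edited versions of $y$. Does a client limited to polynomial time need a longer message?

For substitutions, the search can be replaced by syndrome decoding of $x\oplus y$. Insertions and deletions destroy this structure. For example,
\[
x=(0,1,0,1,0,1,0,1),\qquad y=(1,0,1,0,1,0,1)
\]
are one deletion apart but agree in no position. Efficient codes for the deletion channel restore alignment by placing guard bands in the codeword \cite{TPFV}. That remedy is not available here, because the file is given and the edits have already happened.

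Ma, Ramchandran and Tse \cite{MRT} characterized the minimum rate $R_{min}$ for Markov bursts of deletions. Their achievability proof rests on random binning. Low-complexity schemes have been designed using interaction \cite{VNR,YD,NTGD}, and in the one-way setting for a small number of edits \cite{KE,AVG}. For worst-case files at edit distance $t$, the question of an efficient one-way scheme goes back to Orlitsky \cite{Orl}. After \cite{IMS,BZh}, Haeupler \cite{Hae} obtained $O(t\log(n/t))$ bits, which is optimal up to a constant factor. Universal Slepian--Wolf codes for individual strings are also known \cite{BZi,Mer}, but without efficient decoders. We know of no earlier polynomial-time one-way scheme shown to reach $R_{min}$, or to reach the worst-case limit for an unbounded number of insertions and deletions.

In this paper we reach both limits. The main theorem is not specific to any kind of edit. The decoder forms a probability model $Q$ for the file from whatever it knows, and the message needs only about $\log(1/Q(x))$ bits. The one requirement is that prediction under $Q$ can be restarted in the middle of the file at a small cost. No stationarity or mixing is assumed, the file need not be drawn from $Q$, and the encoder need not know $Q$.

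The scheme cuts the file into rows, delays each row by a random amount, and decodes the resulting array column by column. The random delays spread the information evenly over the columns, wherever in the file it lies. Several ingredients come from earlier work. Guruswami, Nakkiran and Sudan \cite{GNS} used column-by-column decoding for a known, rapidly mixing hidden Markov source. Hassani and Urbanke \cite{HU} used a staircase of shifted rows with Reed--Solomon columns to make polar codes universal; see \cite{ST} for universal polarization with memory. Liu, Xu, Yang and Zhou \cite{LXYZ} recover sparse vectors using row decoders that abstain until they have seen enough hash bits, and our Lemma~\ref{lem:column} applies this mechanism to general product distributions. For few edits we use the hierarchy of fingerprints of \cite{IMS}, with short fingerprints and tolerated false matches as in \cite{Hae}.

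Section~\ref{sec:problem} states the problem and the results. Section~\ref{sec:general} presents the two coding lemmas behind them. Section~\ref{sec:few} treats messages shorter than $\sqrt n$. The appendices contain the proofs.

{\it Notation:} We write $x_i^j=(x_i,\ldots,x_j)$ and $x^j=x_1^j$, and take logarithms to base 2. The symbol $\tilde O$ hides powers of $\log n$. The \emph{cost} of an outcome is the logarithm of the reciprocal of its probability. Statements are for sufficiently large $n$ (or $N$).

\section{Problem Formulation and Main Results}\label{sec:problem}

\subsection{Problem formulation}

\begin{definition}
A scheme of length $m$ consists of a randomized encoder, which maps a file $x\in\{0,1\}^n$ to an $m$-bit message, and a decoder, which estimates $x$ from the message and its side-information. The file and the side-information are fixed before any coins are tossed, and the error probability is taken over the coins. The coins are private unless we say that randomness is shared.
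\end{definition}

A \emph{model} is a probability distribution $Q$ on $\{0,1\}^n$. It is known only to the decoder and typically depends on $y$. A \emph{predictor} for a distribution on strings returns the conditional probability of the next bit given any prefix, as a rational number of polynomial length.

\begin{definition}
A model $Q$ has restart cost $s$ if for each $0\le a<n$ the decoder has a predictor for a distribution $Q_a$ on the last $n-a$ bits such that
\[
Q_a(x_{a+1}^b)\ \ge\ 2^{-s}\,Q(x_{a+1}^b\mid x^a)\qquad\text{whenever $a<b\le n$ and $Q(x)>0$.}
\]
\end{definition}

Two classes of models are of particular interest. A \emph{weighted automaton of width $w$} is a model of the form
\[
Q(x)\ \propto\ u^{\mathsf T}A_1(x_1)A_2(x_2)\cdots A_n(x_n)\,v,
\]
where the $w\times w$ matrices $A_i(0),A_i(1)$ and the vectors $u,v$ have nonnegative rational entries. A model has \emph{context length $s$} if $Q(x_i\mid x^{i-1})$ depends only on $i$, $x_i$ and the preceding $s$ bits.

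\begin{fact}\label{fact:restart}
A weighted automaton of width $w$ has restart cost $\lceil\log w\rceil$, with predictors computable in polynomial time. A model of context length $s$ whose conditional probabilities can be queried has restart cost $s$.
\end{fact}

In the setting of \cite{MRT}, $X^n$ is uniform and $X_i$ is deleted when $D_i=1$. Here $(D_i)$ is a Markov chain that moves from $0$ to $1$ with probability $\beta$ and from $1$ to $0$ with probability $\alpha$. We take $\alpha,\beta$ rational. The conditional law of $X^n$ given $Y=y$ is then a weighted automaton of width at most $2(n+1)$: the state records $D_i$ and the number of bits of $y$ produced so far. The same construction applies to any hidden Markov source passed through any finite-state process of insertions, deletions and substitutions.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For all integers $1\le k,s\le n$ there is a polynomial-time scheme of length
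\begin{equation}\label{eqn:main}
m\le\left(1+(\log n)^{-1/3}\right)k+O\!\left(\sqrt{ns}\,\log^8 n\right),
\end{equation}
whose encoder depends only on $(n,k,s)$, with the following property. For every model $Q$ with restart cost $s$ and every file $x$ with $Q(x)\ge2^{-k}$, the decoder recovers $x$ with probability at least $1-n^{-30}$.
\end{theorem}

A call to a predictor counts as one step. The first consequence is that, for random edits, the scheme competes with every code whatsoever.

\begin{corollary}\label{cor:random}
Let $(X^n,Y)$ have any joint law for which a weighted automaton for $\pP(X^n=\cdot\mid Y=y)$ can be computed from $y$ in time polynomial in $n$. Suppose that some code with $k$-bit messages has error probability $\epsilon$. This code may use unlimited computation, and its encoder may see $Y$. Then there is a polynomial-time scheme of length $(1+o(1))k+\tilde O(\sqrt n)$ with error probability at most $\epsilon+2/n$. In particular, every rate above the minimum rate $R_{min}(\alpha,\beta)$ of \cite{MRT} is achievable in polynomial time.
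\end{corollary}

The second consequence concerns a decoder that knows only a set $S$ containing $x$. By counting, error probability at most $1/2$ for all $x\in S$ requires $m\ge\log|S|-1$.

\begin{corollary}\label{cor:sets}
For every $k\le n$ there is a polynomial-time scheme of length $(1+o(1))k+\tilde O(\sqrt n)$ with the following property. If the decoder is given a nondeterministic automaton of polynomial size accepting a set $S\subseteq\{0,1\}^n$ with $|S|\le2^k$, then it recovers every $x\in S$ with probability at least $1-2n^{-30}$.
\end{corollary}

The files within edit distance $\delta n$ of $y$ form such a set. Hence Corollary~\ref{cor:sets} attains the optimal rate for a fraction $\delta$ of worst-case edits, for every $\delta$.

When there are few edits, the second term of (\ref{eqn:main}) dominates. The next theorem removes it. Fix an integer $c\ge2$. Say that $x$ is \emph{$t$-close} to $y$ if $x$ is obtained from $y$ by replacing at most $t$ disjoint substrings with other strings, where the removed and inserted strings may be empty and have total length at most $ct$. This covers edit distance at most $t$, and also $t$ bursts of bounded average length.

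\begin{theorem}\label{thm:few}
For every $t=t(n)\ge1$ with $t=o(n)$ there is a polynomial-time scheme with shared randomness, of length
\[
m=(1+o(1))\,t\log(n/t),
\]
whose error probability tends to zero uniformly over all pairs in which $x$ is $t$-close to $y$.
\end{theorem}

This length is optimal, since all $\binom nt\ge(n/t)^t$ files of weight $t$ are $t$-close to $y=0^{n-t}$. The proof uses the structure of edits. Some structure is needed, because for general models the threshold $\sqrt n$ is real.

\begin{theorem}\label{thm:lower}
Fix positive integers $r$ and $C$. Let $s=\lceil\log^2n\rceil$ and $\log^3n\le k\le n^{1/r}$. Consider a scheme with unlimited computation and shared randomness, whose decoder learns about the model only through at most $n^C$ queries to its conditional probabilities. Suppose that the error probability is at most $1/n$ for every $x$ and every $Q$ of context length $s$ with $Q(x)\ge2^{-k}$. Then $m\ge(r-o(1))k$.
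\end{theorem}

For these models, $(1+o(1))k$ bits therefore suffice when $k\ge\sqrt n\log^{10}n$, while $(2-o(1))k$ bits are necessary when $\log^3 n\le k\le\sqrt n$.

\begin{remark}
Consider a prefix-free delta format with the instructions ``copy this substring of $y$'' and ``insert these literal bits'', where positions and lengths are written with fixed, efficiently computable integer codes. Give a delta of length $\lambda$ the weight $2^{-\lambda}$. This defines a weighted automaton of polynomial width and total weight at most one. Theorem~\ref{thm:main} therefore applies whenever some delta from $y$ to $x$ has length at most $k$. Thus a server that has never seen $y$ matches the best delta, including block moves, up to the overhead in (\ref{eqn:main}). The same message serves all clients whose versions meet this bound.
\end{remark}

\begin{remark}
In the model of \cite{MRT}, let $\alpha$ be fixed, $\beta\to0$ and $\beta n\to\infty$. With high probability there are $(1+o(1))\beta n$ bursts, of total length $O(\beta n)$. Theorem~\ref{thm:few} then gives the rate $(1+o(1))\beta\log(1/\beta)$, which is the leading term of the expansion of $R_{min}$ found there.
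\end{remark}

\section{Coding for a Model Known Only to the Decoder}\label{sec:general}

In this section $N$ bounds the number of bits about which the decoder is uncertain, and $L=\lceil\log N\rceil$. The encoder does not know which bits these are. We begin with independent bits of small total cost.

\begin{lemma}\label{lem:column}
Let $\kappa=L^8$. For every $M$ there is a random linear map on $\fF_2^M$ with $(1+O(L^{-1/2}\log L))\kappa$ output bits, specified by $O(ML+L^9)$ bits, with the following property. Let $p$ be a product distribution on $\fF_2^M$. Suppose that at most $N$ of its factors are not point masses, and that these give each value probability at least $1/(2N)$. If $p(z)\ge2^{-\kappa}$, then $z$ is recovered from its image and $p$ with probability at least $1-N^{-35}$. Encoding and decoding take time polynomial in $M$ and $N$.
\end{lemma}

The proof is in Appendix~\ref{app:column}. The coordinates are split at random into groups cheap enough for exhaustive search, and each group produces a stream of hash symbols. Once the decoder has identified a group, it can compute the rest of that stream itself. An erasure code across the streams then charges each group only for the symbols it needed.

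The next lemma allows arbitrary dependence within rows.

\begin{lemma}\label{lem:rows}
Let $K,\ell\le N$. For every $M$ there is a random linear map on arrays of $M$ rows $z_1,\ldots,z_M\in\fF_2^\ell$, specified by $O(ML+L^9)$ bits and having at most
\[
(1+L^{-1/3})K+2\ell L^8
\]
output bits, with the following property. Suppose that the decoder knows the rows outside a set $U$, where $|U|\ell\le N$, and has a predictor for a distribution $q_i$ on $\fF_2^\ell$ for each $i\in U$. If
\[
\sum_{i\in U}\log\frac1{q_i(z_i)}\le K,
\]
then it recovers the array with probability at least $1-N^{-30}$. Encoding and decoding take time polynomial in $M$ and $N$.
\end{lemma}

The proof is in Appendix~\ref{app:rows}. Theorem~\ref{thm:main} and its corollaries are deduced in Appendix~\ref{app:main}.

\begin{remark}
The two overheads in Theorem~\ref{thm:main} pull in opposite directions. Each row pays $s$ bits to restart the model, which favors long rows. Lemma~\ref{lem:rows} pays for about $\ell$ partly filled columns, which favors short rows. They balance near $\ell=\sqrt{ns}$. The decoder never chooses an alignment, since its predictor sums over all of them. This is why the scheme does not pay for the residual uncertainty in the deletion pattern, called ``nature's secret'' in \cite{MRT}.
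\end{remark}

\section{Messages Shorter than $\sqrt n$}\label{sec:few}

\subsection{Case 1: A black-box model}

Cut the file into many blocks. The $k$ bits of cost may be spread evenly over the blocks, or they may all lie in one block. In the first situation, a decoder with few queries must find the blocks one after another, and this uses up about $k$ bits of the message. In the second, the message must still hold $k$ bits about one block after all the others are known. When each block is longer than $k$, the two requirements add. Appendix~\ref{app:lower} proves Theorem~\ref{thm:lower} by iterating this observation.

\subsection{Case 2: Few bursts of edits}

For edits, the decoder can narrow down the locations gradually. Each block is divided into $2^b$ children, and each block has an $h$-bit fingerprint with $h\ll b$. There are about $\log(n/t)/b$ levels. It is therefore enough to convey each level of fingerprints with $(1+o(1))tb$ bits, which is just the cost of naming the child in which each burst begins. We do this with Lemma~\ref{lem:rows}, taking the fingerprints of the children of a block as one row.

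Two further costs must be made negligible. First, short fingerprints produce false matches. We show that there are only $O(t/h)$ per level, and that they lie in a small set known to the decoder. Second, each row needs its offset into $y$, and naming that offset would cost about $\log t\gg b$ bits. The true offsets vary slowly, but repetitions in $y$ may prevent the decoder from determining them. Instead, the encoder first conveys a small random sample of the rows. The decoder finds the slowly varying offsets that compress the sample best, and we show that these also compress the remaining rows. Appendix~\ref{app:few} gives the proof of Theorem~\ref{thm:few}.

\section{Concluding Remarks}

We showed that requiring polynomial time does not increase the rate of one-way file synchronization, either for finite-state random edits or for worst-case edits. The schemes are not practical as they stand: the polynomials have high degree and the $o(1)$ terms decay slowly. It remains open to obtain near-linear running time and a polynomially small gap to the limit, and to give an explicit private-coin version of Theorem~\ref{thm:few}. Our results do not address zero-error synchronization, for which the limit itself is open in general; see \cite{EG} for recent progress on the corresponding codes.

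\appendices

\section{Proof of Lemma~\ref{lem:column}}\label{app:column}

We use two standard tools. If $Z$ is a sum of independent variables in $[0,B]$ with mean at most $\mu$, then for $a\ge\mu$ and $0<\epsilon\le1$,
\begin{equation}\label{eqn:chernoff}
\pP(Z\ge a)\le(e\mu/a)^{a/B},\qquad \pP(Z\ge(1+\epsilon)\mu)\le e^{-\epsilon^2\mu/(3B)}.
\end{equation}
Next, let $a_i$ be distinct elements of a finite field. The $d$ Reed--Solomon syndromes $\sum_i z_ia_i^j$, $0\le j<d$, allow $e_1$ erasures and $e_2$ errors in an estimate of $z$ to be corrected in polynomial time whenever $e_1+2e_2\le d$.

\emph{Encoder.} Put
\[
G=\lceil\kappa/\sqrt L\rceil,\quad \sigma=\lceil\log G\rceil,\quad u=\lceil36L/\sigma\rceil+1\le L,\quad
\mu=\frac{\kappa/\sigma+2G}{L^2},\quad d=\lceil(1+1/L)\mu\rceil+4L^2 .
\]
All of the following choices are uniform and independent.
\begin{enumerate}
\item Assign each coordinate to one of $G$ groups. Apply a random $\fF_2$-linear map to the bits of each group, producing a \emph{stream} of $u$ symbols of $\fF_{2^\sigma}$.
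\item Choose a delay $\tau_g\in\{0,\ldots,L^2-1\}$ for each group $g$. For $1\le\nu\le L^2+u$, column $\nu$ is the vector whose $g$th entry is symbol $\nu-\tau_g$ of stream $g$, or zero if there is no such symbol. Send $d$ syndromes of each column.
\item Choose $a_i\in\fF_{2^{40L}}$ for each coordinate, and send $\sum_i z_ia_i^j$ for $0\le j<12L^5$.
\end{enumerate}
These choices are specified by $O(ML+L^9)$ bits. The number of bits sent is
\[
(L^2+u)d\sigma+O(L^6)\le(1+1/L)^2(\kappa+2G\sigma)+O(L^6)=(1+O(L^{-1/2}\log L))\kappa .
\]

\emph{Decoder.} The columns are processed in order. When $j$ symbols of a stream are known, a \emph{candidate} is a value of that group which has cost at most $(j-1)\sigma$ and produces those $j$ symbols. The group permanently accepts the first candidate that appears. In each column, a group that has accepted a candidate computes its entry from it. The entries of the other groups are erased, except for the known zeros. The column is then corrected using its syndromes.

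At most $2^{(u-1)\sigma}=N^{O(1)}$ values of a group have cost at most $(u-1)\sigma$. The same holds for their prefixes of each length, so these values can be listed in polynomial time.

At the end, each group is estimated by its accepted candidate, or by a most probable value if it has none. The estimate agrees with $z$ wherever $p$ is a point mass. The other coordinates are corrected using the syndromes of step 3.

\emph{Analysis.} Let $c_g$ be the cost of the true value of group $g$. Each coordinate costs at most $2L$, and $c_g$ has mean at most $\sqrt L$. Call $g$ \emph{heavy} if $c_g>36L$. By (\ref{eqn:chernoff}), a given set of $L^2$ groups has total cost at least $36L^3$ with probability at most
\[
\left(e/(36\sqrt L)\right)^{18L^2}\le L^{-9L^2}.
\]
There are at most $L^{8L^2}$ such sets. Also $\pP(c_g\ge2L^3)\le L^{-L^2}$. So, except with probability $2^{-\Omega(L^2)}$, fewer than $L^2$ groups are heavy and every $c_g$ is below $2L^3$.

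Now fix the groups. Call $g$ \emph{misled} if, for some $j\le u$, a wrong value of cost at most $(j-1)\sigma$ produces the first $j$ symbols of the true stream. This has probability at most
\[
\sum_{j\le u}2^{(j-1)\sigma}2^{-j\sigma}\le L/G,
\]
independently for different groups. By (\ref{eqn:chernoff}), fewer than $L^2$ groups are misled, except with probability $(e/L)^{L^2}$. Call a group \emph{bad} if it is heavy or misled.

Given its true stream, a group that is not bad accepts its true value after $u_g=\lceil c_g/\sigma\rceil+1\le u$ symbols. It never supplies a wrong entry, and it is erased in column $\nu$ only if $1\le\nu-\tau_g\le u_g$. Over the choice of delays, the number of groups satisfying this condition has mean at most $\sum_gu_g/L^2\le\mu$. Since $\mu\ge L^5$, that number is at most $(1+1/L)\mu$ in every column, except with probability $2^{-\Omega(L^2)}$. Each of the fewer than $2L^2$ bad groups adds at most one erasure or one error. Hence $e_1+2e_2\le d$, and by induction all columns are decoded correctly.

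The final estimate is thus wrong only in bad groups. A value of cost $a$ differs from a most probable value in at most $a$ coordinates. So each bad group has at most $2L^3+(u-1)\sigma\le3L^3$ wrong coordinates, and there are at most $6L^5$ in total. Step 3 corrects them if the $a_i$ of the at most $N$ uncertain coordinates are distinct, which fails with probability at most $N^22^{-40L}\le N^{-38}$. The total failure probability is at most $N^{-35}$. \QED

\section{Proof of Lemma~\ref{lem:rows}}\label{app:rows}

The decoder replaces each predicted probability $q$ by $(1-1/N)q+1/(2N)$. This raises the total cost by at most $N\log\frac{N}{N-1}\le2$. Let $c_{ij}$ be the resulting cost of bit $j$ of row $i$, given the true earlier bits of that row. Set $c_{ij}=0$ if $i\notin U$ or $j\notin\{1,\ldots,\ell\}$. These are fixed numbers in $[0,2L]$ with sum at most $K+2$.

Let $T=\lceil(1+1/L)(K+2)/\kappa\rceil$, and choose independent uniform delays $\tau_i\in\{0,\ldots,T-1\}$. For $1\le\nu<T+\ell$, column $\nu$ is the vector in $\fF_2^M$ whose $i$th entry is bit $\nu-\tau_i$ of row $i$, or zero if there is no such bit. The encoder draws one map from Lemma~\ref{lem:column}, independently of the delays, and applies it to every column. The delays and the map are specified by $O(ML+L^9)$ bits. The output length is at most
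\[
\left(\frac{(1+1/L)(K+2)}{\kappa}+\ell\right)\left(1+O(L^{-1/2}\log L)\right)\kappa\ \le\ (1+L^{-1/3})K+2\ell L^8 .
\]

Let $p^{(\nu)}$ be the product distribution on column $\nu$ obtained by giving each predictor the true earlier bits of its row, with point masses at the known entries. The cost of the true column under $p^{(\nu)}$ is $\sum_ic_{i,\nu-\tau_i}$. The terms are independent, and the mean is at most $(K+2)/T\le\kappa/(1+1/L)$. By (\ref{eqn:chernoff}), the cost exceeds $\kappa$ with probability $e^{-\Omega(L^5)}$.

The true column and $p^{(\nu)}$ are independent of the map, so Lemma~\ref{lem:column} applies to them. There are at most $2N$ columns. With probability at least $1-N^{-30}$, every column is therefore recoverable from its image and $p^{(\nu)}$. Since $p^{(\nu)}$ is computed from the columns before $\nu$, the decoder recovers them all in order. \QED

\section{Proofs of Theorem~\ref{thm:main} and Its Consequences}\label{app:main}

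\noindent\emph{Proof of Theorem~\ref{thm:main}:} Let $\ell=\lceil\sqrt{ns}\rceil$, and cut $x$ into $M=\lceil n/\ell\rceil$ rows. Pad the last row with zeros, which are predicted with certainty. Use $Q_{(i-1)\ell}$ for row $i$. By the chain rule and the definition of restart cost, the total cost is at most
\[
\log(1/Q(x))+Ms\le k+2\sqrt{ns}.
\]
Apply Lemma~\ref{lem:rows} with $K=k+2\sqrt{ns}$ and $N=3n$. The encoder appends the $O(M\log n+\log^9n)$ bits specifying its map, so no shared randomness is needed. The total length satisfies (\ref{eqn:main}). \QED

\medskip
\noindent\emph{Proof of Fact~\ref{fact:restart}:} For each state $j$, normalize the function
\[
x_{a+1}^n\mapsto\big(A_{a+1}(x_{a+1})\cdots A_n(x_n)v\big)_j
\]
to a distribution $Q_{a,j}$, omitting the states for which it vanishes identically. Then $Q(\cdot\mid x^a)$ is a mixture of the $Q_{a,j}$. Their uniform mixture $Q_a$ is therefore at least $Q(\cdot\mid x^a)/w$. Probabilities of prefixes are computed by replacing the later matrices with $A_i(0)+A_i(1)$.

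For context length $s$, let $Q_a$ predict its first $s$ bits uniformly and follow $Q$ afterwards. \QED

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:random}:} By fixing its coins we may assume that the given code is deterministic. For each $y$ it decodes at most $2^k$ files correctly. Those among them with $\pP(x\mid y)<2^{-k}/n$ have total conditional probability at most $1/n$. Hence $\pP(X^n\mid Y)\ge2^{-k}/n$ with probability at least $1-\epsilon-1/n$. Apply Theorem~\ref{thm:main} with $k+\lceil\log n\rceil$ in place of $k$ and $s=O(\log n)$. If $k+\lceil\log n\rceil>n$, send the file itself. \QED

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:sets}:} Let the automaton have at most $w$ states. Use the encoder of Theorem~\ref{thm:main} with $s=\lceil2\log w\rceil+1$. For states $j,j'$, let $S_i(j,j')$ be the set of words of the unpadded length of row $i$ that can lead from $j$ to $j'$.

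Arenas, Croquevielle, Jayaram and Riveros \cite{ACJR} give a randomized algorithm that estimates the number of words of length $n$ accepted by a nondeterministic automaton within a factor $1\pm\epsilon$. It succeeds with probability $3/4$ and runs in time polynomial in $n$, $1/\epsilon$ and the size of the automaton. Taking medians, the decoder can estimate the number of words of $S_i(j,j')$ with any given prefix within a factor $1\pm n^{-2}$, with failure probability $2^{-3n}$. It uses the same private coins for every such estimate. By a union bound, all possible estimates are accurate except with probability $2^{-n}$.

Predict each bit in proportion to the two estimates. This gives every word of $S_i(j,j')$ probability at least $1/(2|S_i(j,j')|)$. Let $q_i$ be the uniform mixture of these distributions over the pairs with $S_i(j,j')\neq\emptyset$. Suppose an accepting path for $x$ visits the states $j_0,\ldots,j_M$ at the row boundaries. Every concatenation of words from the sets $S_i(j_{i-1},j_i)$ lies in $S$, so $\prod_i|S_i(j_{i-1},j_i)|\le2^k$. The total cost of the rows is thus at most $k+Ms$, and Lemma~\ref{lem:rows} applies as before. \QED

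\section{Proof of Theorem~\ref{thm:few}}\label{app:few}

Implied constants may depend on $c$. A file that is $t$-close to $y$ is determined by at most $t$ positions in $y$, together with $O(t)$ bits for the lengths and contents of the replacements. There are at most $2^{t\log(n/t)+O(t)}$ such files, and a nondeterministic automaton of polynomial size accepts them. For $t\ge n^{2/3}$ the theorem therefore follows from Corollary~\ref{cor:sets}. Two ranges remain:
\begin{align*}
\text{middle range:}&\quad(\log n)^{1/10}<t<n^{2/3}, & h&=\lceil(\log t)^{2/3}\rceil, & b&=\lceil(\log t)^{5/6}\rceil;\\
\text{small range:}&\quad t\le(\log n)^{1/10}, & h&=\lceil(\log n)^{1/5}\rceil, & b&=\lceil(\log n)^{1/4}\rceil .
\end{align*}
In both, $h=o(b)$ and $b=o(\log(n/t))$. Let $J=\lceil\log(n/t)/b\rceil\le\log n$. Append the same number of zeros to $x$ and $y$ so that $x$ has length $t2^{bJ}\le n^2$. Bits of $y$ outside its range are read as zero.

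\emph{Blocks.} For $0\le j\le J$, level $j$ divides $x$ into $t2^{bj}$ equal blocks. Each block on a level $j<J$ has $2^b$ children on level $j+1$. The \emph{fingerprint} of a block $v$ is $H_vx_v$, where $x_v$ is its content and the $H_v$ are independent uniformly random linear maps to $\fF_2^h$. On level $J$ the blocks are single bits, and $H_v$ instead pads the bit with zeros.

The $th$ fingerprint bits of level $0$ are sent directly. We will convey level $j+1$, given the earlier levels, with $(1+o(1))tb$ bits. Level $J$ reveals $x$, and the total length is
\[
th+(1+o(1))tbJ=(1+o(1))t\log(n/t).
\]
All objects below are defined from the true fingerprints. By induction on the level, the decoder computes them correctly unless one of the listed failure events occurs.

\emph{Offsets.} Let $t_1=(c+1)t$. An \emph{offset} is an integer in $[-t_1,t_1]$. Merge adjacent replacements, and mark in $x$ the inserted bits and the position following each replacement. There are at most $t_1$ marked positions, forming at most $t$ intervals. There are offsets $\delta_0=0,\delta_1,\delta_2,\ldots$, changing value at most $t$ times, such that
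\[
\sum_i|\delta_i-\delta_{i-1}|\le t_1,\qquad\text{and}\qquad \delta_i=\delta_{i-1},\quad x_i=y_{i+\delta_i}\quad\text{for unmarked $i$.}
\]
A block is \emph{dirty} if it contains a marked position, and \emph{clean} otherwise. Each level has at most $t_1$ dirty blocks, forming at most $t$ runs.

Let $\delta(v)$ be the offset at the first position of $v$, and let $y_{v+\gamma}$ be the part of $y$ at the positions of $v$ shifted by $\gamma$. The offset $\gamma$ is \emph{right} for $v$ if $y_{v+\gamma}=x_v$. It \emph{fits} $v$ if $H_vy_{v+\gamma}=H_vx_v$. If $v$ is clean, $\delta(v)$ is right for $v$. A wrong offset fits with probability at most $2^{-h}$.

\subsection*{Step 1: Confining the uncertainty}

In the small range, call every block \emph{open} and skip this step. In the middle range let $A=\lceil20(\log t)/h\rceil$. A block on level $i$ is \emph{settled} if a single offset fits it and all its descendants down to level $i+A-1$. A block on level $j$ is \emph{open} if it has no settled ancestor on the levels up to $j-A$. The open blocks of level $j$ are determined by the levels before $j$. The decoder reads the content of any other block from $y$, using an offset that settles its earliest settled ancestor.

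Clean blocks are settled. So an earliest settled ancestor lies on level $0$ or has a dirty parent, and there are at most $(J+1)t_12^b$ such blocks. An offset that is wrong for a block is wrong for some descendant on each later level. It therefore settles the block with probability at most $2^{-Ah}\le t^{-20}$. Since $J\le t^{10}$ and $2^b=t^{o(1)}$, a union bound over these blocks and all $2t_1+1$ offsets shows that all contents read in this way are correct, with probability $1-o(1)$.

An open block on a level $j\ge A$ descends from a dirty block on level $j-A$. Hence every level has at most $t_12^{bA}$ open blocks. Put
\[
\ell=h2^b,\qquad N=\min\{\ell\,t_12^{bA},\,n^3\},\qquad L=\lceil\log N\rceil .
\]
Then $\ell$ times the number of open blocks on any level $j<J$ is at most $N$, and
\begin{equation}\label{eqn:params}
\log t\le L=O((\log t)^{7/6}),\qquad L/h=O(h),\qquad \log L=O(h),\qquad \ell L^8=t^{o(1)} .
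\end{equation}

\subsection*{Step 2: Guessing the open blocks}

Fix $j<J$ and let $p=2t_1$. A \emph{plan} is a sequence of offsets $(\gamma_0,\ldots,\gamma_p)$ with $|\gamma_0|+\sum_i|\gamma_i-\gamma_{i-1}|\le t_1$. There are $2^{O(t)}$ plans. A plan is executed greedily, as in the furthest-reaching method for edit distance \cite{Ukk}. Start with $i=0$ and scan the open blocks of level $j$ from left to right. If $\gamma_i$ fits $v$, \emph{guess} that $x_v=y_{v+\gamma_i}$. Otherwise declare $v$ \emph{suspect}, increase $i$, and move to the next block. The execution fails if $i$ exceeds $p$.

A \emph{parse} is a plan together with at most $p$ open blocks, called breaks, such that $\gamma_i$ fits every other open block that is preceded by exactly $i$ breaks. A parse exists. Take as breaks the open blocks that are dirty or whose $\delta(v)$ differs from that of the previous open block. Let $\gamma_0$ be $\delta(v)$ for the first open block and $\gamma_i$ be $\delta(v)$ for the $i$th break, and repeat the last offset as needed.

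The decoder finds some parse by dynamic programming, with a state consisting of the block, $i$, $\gamma_i$ and the variation used. It then executes that plan. By induction, the $i$th suspect can occur only if there is an $i$th break, and not before it. So the execution succeeds.

To count wrong guesses, condition on the levels before $j$ and fix any plan. Each block is tested once, with a fresh map $H_v$. Given the earlier tests, a test with a wrong offset passes with probability $2^{-h}$. If a successful execution makes at least $D$ wrong guesses, then at least $D$ of the first $D+p$ such tests pass. This has probability at most $2^{D+p}2^{-hD}$. Summing over all plans and levels gives
\[
J\,2^{O(t)-(h-1)D}.
\]
Take $D=\lceil C_0t/h\rceil$ with a large constant $C_0$. In the middle range the bound is at most $t^{10}2^{-t}$. In the small range $D=1$, and the bound is $2^{-(1-o(1))h}$. So with probability $1-o(1)$, the decoder makes fewer than $D$ wrong guesses on every level.

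\subsection*{Step 3: Describing the next level}

The \emph{row} of a block $v$ on level $j$ is the list of the fingerprints of its children. It has $\ell=h2^b$ bits. The decoder knows the rows of the blocks that are not open. Call an open block \emph{changed} if it is suspect or its row differs from the row computed from the guess. There are at most $p+D=O(t)$ changed blocks.

A \emph{script} for $v$ consists of an initial offset and a left-to-right list of disjoint patches. A patch covers $r\ge1$ consecutive children, states their fingerprints, and adds an integer $\Delta$ to the current offset, keeping it in $[-t_1,t_1]$. A child $u$ outside the patches is assigned $H_uy_{u+\gamma}$, where $\gamma$ is the current offset. In this way each script produces a row.

Fix a prefix code that spends $O(\log(2+|a|))$ bits on an integer $a$. Given an offset $\theta$, called the \emph{hint}, write a script as follows. First write the initial offset minus $\theta$. Then, for each patch, write:
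\begin{itemize}
\item a bit $1$, and a bit telling whether the patch starts at the first child;
\item if it does not, $b$ bits naming the child where it starts;
\item the integers $r$ and $\Delta$, and the $rh$ fingerprint bits.
\end{itemize}
A bit $0$ ends the script. Let $\Lambda_v(\theta)$ be the length of the shortest script producing the true row of $v$. Changing the hint changes $\Lambda_v$ by $O(\log(2t))$. Using a single patch shows that $\Lambda_v(\theta)\le\ell+O(b+\log t)$.

If $W\ge2$ and the hints satisfy $|\theta_v-\delta(v)|\le W$, then
\begin{equation}\label{eqn:scripts}
\sum_{v\text{ changed}}\Lambda_v(\theta_v)\le tb+O(th+t\log W).
\end{equation}
To see this, start each script at $\delta(v)$, patch each maximal run of dirty children, and follow the true offsets. The number of patches, the sum of their $r$, and the sum of their $|\Delta|$ are each at most $t_1$. A patch that does not start at a first child begins a run of dirty blocks on level $j+1$. So at most $t$ patches pay the $b$ bits.

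\emph{The small range.} Here no guess is wrong, so only the rows of the suspects are unknown. Use the hint $0$. By (\ref{eqn:scripts}) with $W=t_1$, their scripts have total length at most some fixed $K=tb+O(th)=o(\log n)$. The decoder lists the at most $2^{K+1}=n^{o(1)}$ possibilities. The encoder sends a fresh random linear hash of all fingerprints of level $j+1$, with $K+h=(1+o(1))tb$ bits. The probability that a wrong possibility survives on some level is at most $J2^{1-h}=o(1)$. This completes the small range. From now on $t$ is in the middle range.

\emph{Predictors.} Give a script of length $\lambda$ the weight $2^{-\lambda}$, and give a row the total weight of the scripts producing it. These row weights are computed by a weighted automaton of polynomial width, whose state is the current offset and the number of children left in the current patch. A shortest-path computation on the same states gives $\Lambda_v(\theta)$ once the row is known. By Kraft's inequality the weights sum to at most one. After normalization, the true row therefore has cost at most $\Lambda_v(\theta)$.

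For a suspect, the decoder uses this distribution. For any other open block, it mixes this distribution, with weight $1/N$, with the point mass at the guessed row. The unchanged rows then cost at most $2$ in total. A changed row costs at most $\Lambda_v(\theta)$, plus $L$ if it is not suspect. By (\ref{eqn:params}), these extra terms sum to at most $DL=O(th)$.

\subsection*{Step 4: Learning the hints}

Using fresh shared randomness, sample each block of level $j$ independently with probability $1/L$. The encoder applies Lemma~\ref{lem:rows} twice with independent maps, first to the sampled rows and then to the others.

For the sampled rows the decoder uses the hint $0$. With this hint, all open rows together cost $O(tL)$ by (\ref{eqn:scripts}), so the sampled ones have expected cost $O(t)$. Each of the $O(t)$ changed rows costs $t^{o(1)}$. By Hoeffding's inequality, the sampled rows cost at most some fixed $K_1=O(t)$, except with probability $\exp(-t^{1-o(1)})$. The first application of Lemma~\ref{lem:rows} uses this $K_1$.

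Let $W=L^6$. Let $\Theta$ be the set of assignments of hints to the open blocks that change value at most $t_1/W$ times from left to right. Then
\[
|\Theta|\le\big((N+1)(2t_1+1)\big)^{t_1/W+1}=2^{O(t/L^5)} .
\]
Some $\theta^*\in\Theta$ satisfies $|\theta_v^*-\delta(v)|\le W$ for every open $v$. Indeed, start at the true offset and reset the hint to it whenever they differ by more than $W$.

Having recovered the sampled rows, the decoder knows which of them are changed. It computes an assignment $\hat\theta\in\Theta$ minimizing the sum of $\Lambda_v(\theta_v)$ over the sampled changed blocks. This is a dynamic program whose state is the block, the hint, and the number of changes used.

For changed $v$, put $e_v(\theta)=\Lambda_v(\theta)-\min_{\theta'}\Lambda_v(\theta')$, which lies in $[0,O(L)]$. For $\theta\in\Theta$, let $E(\theta)$ be the sum of $e_v(\theta_v)$ over all changed blocks, and let $\hat E(\theta)$ be the sum over the sampled ones. The set $\Theta$ and the functions $e_v$ are independent of the sample. Hoeffding's inequality gives, for each $\theta\in\Theta$,
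\[
\pP\big(|L\hat E(\theta)-E(\theta)|>t\big)\le2\exp(-\Omega(t/L^4)).
\]
By the bound on $|\Theta|$, except with probability $\exp(-t^{1-o(1)})$, no $\theta\in\Theta$ has such a deviation. Since $\hat\theta$ minimizes $\hat E$, we then have $E(\hat\theta)\le E(\theta^*)+2t$. Combining this with (\ref{eqn:scripts}) and (\ref{eqn:params}) gives
\[
\sum_{v\text{ changed}}\Lambda_v(\hat\theta_v)\le\sum_{v\text{ changed}}\Lambda_v(\theta^*_v)+2t\le tb+O(th).
\]
With the hints $\hat\theta$, the remaining rows therefore cost at most some fixed $K_2=tb+O(th)$. The second application of Lemma~\ref{lem:rows} uses this $K_2$.

Both $K_1$ and $K_2$ depend only on $t$ and $c$, and both are at most $N$. In each application, the rows and predictors are independent of the map used. The two outputs have total length at most
\[
(1+L^{-1/3})(K_1+K_2)+4\ell L^8=(1+o(1))tb .
\]
Summed over the $J\le t^{10}$ levels, the failure probability of this step is at most $t^{10}\big(2t^{-30}+\exp(-t^{1-o(1)})\big)=o(1)$. Since $N\le n^3$, every step takes polynomial time. \QED

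\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

We use a compression argument of the kind used for oracle lower bounds in \cite{GT}. Let $B=\lfloor k/s\rfloor$, which tends to infinity, and let $n_0=B^{r-1}k\le n$. Consider files that are zero after position $n_0$. Divide $\{1,\ldots,n_0\}$ into a $B$-ary tree of intervals of depth $r-1$, whose leaves have length $k$. The tree has at most $2B^{r-1}\le n/2$ nodes.

For each file $x$ and node $I$, define a model $Q_{x,I}$ of context length $s$. A query consists of a position $i$ and a context.
\begin{itemize}
\item If $i\notin I$, the model predicts $x_i$ with certainty.
\item If $i$ lies in a child $I'$ of $I$, beyond its first $s$ positions, and the context is $x_{i-s}^{i-1}$, the model also predicts $x_i$ with certainty. We say that this query \emph{hits} $I'$.
\item In all other cases the model predicts a fair bit.
\end{itemize}
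The cost of $x$ is $k$ if $I$ is a leaf, and $Bs\le k$ otherwise. The message does not depend on $I$. By a union bound and averaging, we can fix all coins so that at least $2^{n_0-1}$ files $x$ are decoded correctly under $Q_{x,I}$ for every $I$. We give a short description of each such file.

The description starts with the $m$-bit message. It continues in stages. At the start of a stage, the reader knows $x$ outside a node $I$, initially the root, and simulates the decoder on $Q_{x,I}$. If $I$ is a leaf, the reader can answer every query and obtains $x$.

Otherwise, at the first hit on each child $I'$, the description contains a record. The record gives the number of that query and the $|I'|-s$ bits of $x_{I'}$ outside the queried context. The query itself identifies $I'$ and supplies the other $s$ bits. Before this hit, all queries in $I'$ are answered by a fair bit. After it, the reader knows $x_{I'}$ and can answer all of them. When $B-1$ children have been hit, the stage is complete, and the next stage starts with the remaining child. If the decoder halts earlier, it outputs $x$ and the description ends.

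A record is shorter than the child it reveals by $s-O(\log n)>0$ bits. A complete stage therefore saves
\[
S=(B-1)(s-O(\log n))=(1-o(1))k
\]
bits compared with writing out those children, and $S\le k$. If the process reaches a leaf, the total saving is $(r-1)S+k\ge rS$. If it ends at depth $d\le r-2$, then at least two children are never written, and the saving is at least
\[
dS+2B^{r-2-d}k\ \ge\ dS+(r-d)k\ \ge\ rS .
\]
Thus $2^{n_0-1}$ files have distinct descriptions of length at most $m+n_0-rS$. It follows that $m\ge rS-2=(r-o(1))k$. \QED

\begin{thebibliography}{99}
\footnotesize

\bibitem{SW} D. Slepian and J. K. Wolf, ``Noiseless coding of correlated information sources,'' \emph{IEEE Trans. Inf. Theory}, vol. 19, 1973.

\bibitem{TPFV} I. Tal, H. D. Pfister, A. Fazeli and A. Vardy, ``Polar codes for the deletion channel: weak and strong polarization,'' arXiv:1904.13385.

\bibitem{MRT} N. Ma, K. Ramchandran and D. Tse, ``Efficient file synchronization: a distributed source coding approach,'' arXiv:1102.3669.

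\bibitem{VNR} R. Venkataramanan, V. Narasimha Swamy and K. Ramchandran, ``Low-complexity interactive algorithms for synchronization from deletions, insertions, and substitutions,'' arXiv:1310.2026.

\bibitem{YD} S. M. S. Tabatabaei Yazdi and L. Dolecek, ``A deterministic polynomial-time protocol for synchronizing from deletions,'' arXiv:1207.0290.

\bibitem{NTGD} H. Ni, L. Tauz, R. Gabrys and L. Dolecek, ``Improved interactive protocol for synchronizing from deletions,'' arXiv:2512.06606.

\bibitem{KE} S. Kas Hanna and S. El Rouayheb, ``Guess \& Check codes for deletions, insertions, and synchronization,'' arXiv:1705.09569.

\bibitem{AVG} M. Abroshan, R. Venkataramanan and A. Guill\'en i F\`abregas, ``Multilayer codes for synchronization from deletions and insertions,'' arXiv:1705.06670.

\bibitem{Orl} A. Orlitsky, ``Interactive communication: balanced distributions, correlated files, and average-case complexity,'' in \emph{Proc. FOCS}, 1991.

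\bibitem{IMS} U. Irmak, S. Mihaylov and T. Suel, ``Improved single-round protocols for remote file synchronization,'' in \emph{Proc. INFOCOM}, 2005.

\bibitem{BZh} D. Belazzougui and Q. Zhang, ``Edit distance: sketching, streaming, and document exchange,'' in \emph{Proc. FOCS}, 2016.

\bibitem{Hae} B. Haeupler, ``Optimal document exchange and new codes for insertions and deletions,'' in \emph{Proc. FOCS}, 2019; arXiv:1804.03604.

\bibitem{BZi} B. Bauwens and M. Zimand, ``Universal almost optimal compression and Slepian--Wolf coding in probabilistic polynomial time,'' arXiv:1911.04268.

\bibitem{Mer} N. Merhav, ``Universal Slepian--Wolf coding for individual sequences,'' arXiv:2403.07409.

\bibitem{GNS} V. Guruswami, P. Nakkiran and M. Sudan, ``Algorithmic polarization for hidden Markov models,'' arXiv:1810.01969.

\bibitem{HU} S. H. Hassani and R. Urbanke, ``Universal polar codes,'' in \emph{Proc. ISIT}, 2014; arXiv:1307.7223.

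\bibitem{ST} B. Shuval and I. Tal, ``Universal polarization for processes with memory,'' in \emph{Proc. ISIT}, 2019.

\bibitem{LXYZ} T. Liu, R. Xu, T. Yang and K. Zhou, ``Linear set reconciliation with $O(d)$ additive redundancy,'' arXiv:2611.11409.

\bibitem{EG} E. En Gad, ``Polynomially larger deletion codes by linear hashing of substring counts,'' arXiv:2609.19493.

\bibitem{ACJR} M. Arenas, L. A. Croquevielle, R. Jayaram and C. Riveros, ``\#NFA admits an FPRAS: efficient enumeration, counting, and uniform generation for logspace classes,'' \emph{J. ACM}, vol. 68, 2021.

\bibitem{Ukk} E. Ukkonen, ``Algorithms for approximate string matching,'' \emph{Information and Control}, vol. 64, 1985.

\bibitem{GT} R. Gennaro and L. Trevisan, ``Lower bounds on the efficiency of generic cryptographic constructions,'' in \emph{Proc. FOCS}, 2000.

\end{thebibliography}
\end{document}
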